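\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\bar\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Uniform estimates force a product structure]{Uniform estimates of the Cauchy-Riemann equation force a product structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at a pseudoconvex boundary point near which the Levi form has constant rank, $\db u=f$ has local bounded solutions for all bounded $\db$-closed $(0,1)$-forms $f$ if and only if the boundary is locally the product of a strongly pseudoconvex hypersurface and a complex ball. The obstruction also applies to global estimates. As a consequence, a bounded symmetric domain admits uniform estimates if and only if it is a product of balls. This answers a question of Henkin and Leiterer from 1984 and proves a conjecture of Sergeev.
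\end{abstract}
\maketitle

\section{Introduction}

A basic problem in several complex variables is to read off from the boundary of a domain whether the $\db$-equation can be solved with bounds. A bounded domain $\Omega\subset\C^n$ has \emph{uniform estimates in degree $q$} if every bounded $\db$-closed $(0,q)$-form $f$ on $\Omega$ equals $\db u$ for some $u$ with $\|u\|_\infty\le C_\Omega\|f\|_\infty$. The ball and the polydisc have this property for $q=1$. They are the simplest bounded symmetric domains, and the following question concerns the others.

\medskip

{\bf Problem} (Henkin-Leiterer \cite[p.~200]{HL}): Are there uniform estimates for $\db u=f$ on the classical Cartan domains of rank at least two?

\medskip

Sergeev conjectured that the answer is negative for the Lie balls of dimension at least three. See \cite[\S1]{DLT} for the problem and the conjecture. We settle both by means of a general geometric criterion.

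\medskip

Uniform estimates were proved on strongly pseudoconvex domains by Grauert-Lieb \cite{GL} and Henkin \cite{H}, on pseudoconvex domains of finite type in $\C^2$ by Fefferman-Kohn \cite{FK}, and on convex domains of finite type by Diederich-Fischer-Forn{\ae}ss \cite{DFF}. Smooth pseudoconvex counterexamples were constructed by Sibony \cite{S} in $\C^3$ and by Berndtsson \cite{B} in $\C^2$. Very recently Du \cite{Du} found one of finite type in $\C^3$.

\medskip

Among domains whose boundaries are filled by complex manifolds, products are the best understood. Kerzman \cite{K} asked for uniform estimates on the polydisc in 1971, and Sergeev-Henkin \cite{SH} obtained uniform estimates on products of strictly convex domains. Building on Chen-McNeal \cite{CM} and Dong-Pan-Zhang \cite{DPZ}, Yuan \cite{Y} showed that on a product of $C^2$ planar domains the canonical solution is bounded whenever the datum is; see also Li \cite{Li}. On the Cartan domains, Dong-Li-Treuer \cite{DLT} found bounded solutions under stronger assumptions on the datum.

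\medskip

Our main result is a converse to these theorems on products. Let $\Omega\subset\C^n$ be pseudoconvex. We call $p\in\partial\Omega$ \emph{regular} if $\Omega$ has $C^\infty$ boundary near $p$ and the Levi form has constant rank $r$ near $p$. The number $k=n-1-r$ is the \emph{nullity}. Regular points are open and dense in the smooth part of the boundary. We call $p$ a \emph{product point} if a neighborhood of $p$ in $\partial\Omega$ is CR diffeomorphic to $\mathbb B^k\times X$, where $\mathbb B^k\subset\C^k$ is a ball and $X\subset\C^{r+1}$ is a smooth strongly pseudoconvex hypersurface (a smooth curve if $r=0$).

\begin{thm}\label{local}
Let $p$ be a regular boundary point of a pseudoconvex domain $\Omega\subset \C^n$. The following are equivalent.
\begin{enumerate}
\item For every neighborhood $U$ of $p$ and every bounded $\db$-closed $(0,1)$-form $f$ on $\Omega\cap U$, the equation $\db u=f$ has a bounded solution on $\Omega\cap V$ for some neighborhood $V$ of $p$.
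\item $p$ is a product point.
\end{enumerate}
\end{thm}

A domain with uniform estimates in all degrees must also be a product at every regular point.

\begin{thm}\label{global}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, and let $p$ be a regular point of nullity $k$ which is not a product point.
\begin{enumerate}
\item Uniform estimates fail on $\Omega$ in at least one of the degrees $1,\dots,k+1$.
\item Suppose that $k=1$, which is automatic if $n=3$, and that $\Omega$ is smoothly bounded or convex. Then there is a $\db$-closed $(0,1)$-form $f$, continuous on $\overline\Omega$, such that $\db u=f$ has no bounded solution on $\Omega\cap V$ for any neighborhood $V$ of $p$.
\end{enumerate}
\end{thm}

This leads to the solution of the Henkin-Leiterer problem, including the exceptional and the reducible domains.

\begin{thm}\label{sym}
Let $\Omega$ be a bounded symmetric domain in its Harish-Chandra realization. Then $\Omega$ has uniform estimates in degree $1$ if and only if it is a product of balls. If $\Omega$ is irreducible of rank at least two, there is a $\db$-closed $(0,1)$-form $f$, continuous on $\overline\Omega$, such that every solution of $\db u=f$ is unbounded near every boundary point.
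\end{thm}

Here is the idea of the proof. Near a regular point the boundary is foliated by complex manifolds. If it is not a product, the transversal complex structure varies along some leaf. At high frequency, a bounded solution then resembles a family of entire functions whose permitted growth varies along the leaf. By Carlson's theorem there is a discrete set which is a zero set at some points of the leaf and a set of uniqueness at others. This gives data which vanish on certain leaves, while no solution obeying a prescribed bound can be small on all of those leaves. We place a new datum of much higher frequency on these leaves and repeat. The data do not add up, but the solutions do, by orthogonality.

The geometric obstruction to straightening a Levi foliation goes back to Freeman \cite{F2}, and Sergeev \cite{Se} studied it for the future tube. The passage from high frequencies to a weighted problem is in the spirit of \cite{B, S}, and the superposition of separated scales recalls Ornstein's non-inequality \cite{O}. The positive statements rest on the known estimates for products. The main new point is their converse.

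\section{Proof of the Theorems}

Derivatives are taken in the sense of distributions, smooth means $C^\infty$, and \emph{flat} means vanishing to infinite order. Besides H\"ormander's $L^2$ existence theorem we use the following results.

\begin{itemize}
\item[(A)] Let $D$ be a bounded domain which is smooth and pseudoconvex \cite{Ko}, or convex \cite{Df}. Every $\db$-closed $(0,q)$-form in $C^\infty(\overline D)$, $q\geq1$, is $\db$ of a form in $C^\infty(\overline D)$. By the open mapping theorem, data tending to $0$ in $C^\infty(\overline D)$ have solutions tending to $0$.
\item[(B)] If $\Omega$ is pseudoconvex and smooth near $p\in\partial\Omega$, there are arbitrarily small smoothly bounded pseudoconvex domains $\Omega'\subset\Omega$ which agree with $\Omega$ near $p$ \cite{Be}.
\item[(C)] Let $\mathcal C$ be the Cauchy-Leray boundary integral of a smoothly bounded strongly convex domain $D$. Its kernel is holomorphic in $z\in D$ and has $L^1(\partial D)$ norm at most $C\log(2+1/\operatorname{dist}(z,\partial D))$. For $U\in C^1(\overline D)$ one has $\|U-\mathcal CU\|_{C^{1/2}(D)}\le C\|\db U\|_\infty$ \cite{HR, HL}.
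\item[(D)] (Carlson \cite[\S9.2]{Bo}) An entire function of exponential type which is $O(e^{c|s|})$ on the imaginary axis for some $c<\pi$, and vanishes at $0,1,2,\dots$, is identically zero.
\end{itemize}

We also need an elementary regularization.

\begin{lem}\label{reg}
Let $D\subset\C^N$ be bounded and open, let $\delta$ be the distance to $\partial D$, and let $u\in L^1_{loc}(D)$ satisfy $|\db u|\le M$.
\begin{enumerate}
\item $u$ is continuous, and a uniformly bounded family of such functions is precompact for locally uniform convergence.
\item Suppose $|\db u-f|\le m$ with $f$ and $m$ continuous, and let $P$ be a holomorphic map into $D$. For each coordinate $\zeta$ of the source, the coefficient of $d\bar\zeta$ in $\db(u\circ P)-P^*f$ is bounded by $(m\circ P)|\partial_\zeta P|$.
\item There is $\tilde u\in C^\infty(D)$ such that $|u-\tilde u|\le CM\delta$, $|\db\tilde u|\le CM$, and $\delta(z)|d\tilde u(z)|$ is at most $C$ times the mean of $|u|$ over the ball $B(z,\delta(z)/2)$. Here $C$ depends only on $N$.
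\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_\epsilon$ be a radial mollifier. The Dirac mass minus $\rho_\epsilon$ is the Laplacian of a function $G_\epsilon$ supported in $\{|z|\le\epsilon\}$ with $\|dG_\epsilon\|_{L^1}=C\epsilon$. Where $\delta>\epsilon$ we therefore have
$$|u-u*\rho_\epsilon|=\Big|4\sum_j\partial_{z_j}G_\epsilon*\partial_{\bar z_j}u\Big|\le CM\epsilon .$$
This gives (1). For (2), apply the chain rule to $u*\rho_\epsilon$ and let $\epsilon\to0$. For (3), take a Whitney partition of unity $\{\phi_i\}$ and put $\tilde u=\sum\phi_i\,(u*\rho_{\epsilon_i})$, where $c\delta\le\epsilon_i\le\delta/2$ on $\supp\phi_i$. The first and third estimates are immediate. The second follows from
$\db\tilde u=\sum\phi_i\,(\db u*\rho_{\epsilon_i})+\sum(u*\rho_{\epsilon_i}-u)\db\phi_i$.
\end{proof}

\subsection{The model case}

Fix $\mu>0$, write $z=x+iy\in\C$, and put
$$h(z)=e^{-\mu z^2}\sin(\mu z^2),\qquad E=\{\pm\sqrt{\pi j/\mu}: j=0,1,2,\dots\}.$$
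Then $h=0$ on $E$ and
\begin{equation}\label{hbound}
|h(z)|\le\exp\big(2\mu y^2-\mu(|x|-|y|)^2\big).
\end{equation}
The derivatives of $h$ obey the same bound up to polynomial factors.

The key observation is that the constant $2\mu$ is critical: \emph{an entire function $W$ which vanishes on $E$ and satisfies $|W|\le Le^{\kappa_0y^2}$ with $0<\kappa_0<2\mu$ is identically zero.} Indeed, $W(z)+W(-z)$ and $z(W(z)-W(-z))$ are entire functions of exponential type in $s=\mu z^2/\pi$, and they vanish at $s=0,1,2,\dots$. For imaginary $s$ we have $\kappa_0y^2=\pi\kappa_0|s|/(2\mu)$, so both are zero by (D).

Let $\Delta\subset\C$ be a disc, $K\subset\Delta$ a compact set with $\Delta\setminus K$ connected, and $\Delta_0\subset\Delta\setminus K$ a disc. Let $b$ be a smooth function supported in $K$ such that $\int_\Delta bg\,dA\ne0$ for some holomorphic function $g$ on $\Delta$. Fix $0<\kappa_0<2\mu$ and $\kappa>0$.

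\begin{lem}\label{model}
For every $L>0$ there are $\epsilon_0>0$ and a finite set $E_0\subset E$ with the following property. Let $W(\zeta,z)$ be continuous on $\Delta\times\C$ and entire in $z$, and assume
\begin{gather*}
|W|\le Le^{\kappa y^2},\quad |\partial_{\bar\zeta}W-b(\zeta)h(z)|\le\epsilon_0e^{\kappa y^2}\quad\text{on }\Delta\times\C,\\
|W|\le Le^{\kappa_0y^2}\quad\text{on }\Delta_0\times\C .
\end{gather*}
Then $\int_\Delta|W(\zeta,\sigma)|^2dA(\zeta)\ge\epsilon_0$ for some $\sigma\in E_0$.
\end{lem}

\begin{proof}
Otherwise take counterexamples with $\epsilon_0\to0$ and $E_0$ increasing to $E$. By Lemma \ref{reg}(1), a subsequence converges locally uniformly. The limit $W$ satisfies the two growth bounds, vanishes on $\Delta\times E$, and solves $\partial_{\bar\zeta}W=bh$. By the key observation, $W=0$ on $\Delta_0\times\C$. Since $W$ is holomorphic on $(\Delta\setminus K)\times\C$, it vanishes there. Thus $W(\cdot,z)$ has compact support, and $h(z)\int bg\,dA=\int g\,\partial_{\bar\zeta}W\,dA=0$ for every $z$. This is a contradiction.
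\end{proof}

\subsection{The Levi foliation}\label{foliation}

Let $p$ be regular. Near $p$, the null spaces of the Levi form are tangent to a smooth foliation of $M=\partial\Omega$ by $k$-dimensional complex manifolds \cite{F1}. Choose affine coordinates in $\C^k\times\C^{r+1}$ with $p=0$ and with the leaf through $p$ tangent to the first factor. Let $X\subset\C^{r+1}$ be a small neighborhood of $0$ in the slice of $M$ over $\zeta=0$. The leaves are graphs, so $M$ is parametrized by
$$\Gamma(\zeta,\xi)=(\zeta,\gamma(\zeta,\xi)),\qquad\gamma(0,\xi)=\xi .$$
Here $\xi\in X$, the variable $\zeta$ ranges over a neighborhood of a small closed ball $\overline G\subset\C^k$ centered at $0$, and $\gamma$ is smooth and holomorphic in $\zeta$.

The slices $M_\zeta=\gamma(\zeta,X)$ are strongly pseudoconvex, because their complex tangent spaces are complementary to the Levi null spaces. Let $\vartheta$ be a real $1$-form on $M$ whose kernel is the complex tangent bundle $HM$. If a vector field $Y$ is tangent to the leaves, the Lie derivative $\mathcal L_Y\vartheta=d\vartheta(Y,\cdot)$ vanishes on $HM$. Hence $\gamma(\zeta,\cdot):X\to M_\zeta$ is a contact map.

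Let $N_\zeta(\xi)$ be the kernel of the complexified differential $d_\xi\gamma(\zeta,\cdot):\C\otimes T_\xi X\to\C^{r+1}$. This is the pull-back of $T^{0,1}M_\zeta$. We call $\xi$ \emph{twisted} if $N_\zeta(\xi)$ is not constant for $\zeta\in G$. This can only happen when $r,k\geq1$. If no point near $0$ is twisted, then $\Gamma$ is a CR diffeomorphism there, and $p$ is a product point.

\begin{eg}\label{siegel}
The Siegel half-space of symmetric matrices $\left(\begin{smallmatrix}\zeta&z\\ z&w\end{smallmatrix}\right)$ with positive definite imaginary part is $\{\im\zeta>0,\ \im w>(\im z)^2/\im\zeta\}$. Over $\im\zeta>0$ its boundary has Levi rank one, and the leaves are
$$z=x+\zeta\eta,\qquad w=t+\zeta\eta^2,\qquad(x,\eta,t)\in\R^3 .$$
On the leaf $z=w=0$, the space $N_\zeta$ is spanned by $\partial_\eta-\zeta\partial_x$. So this leaf is twisted.
\end{eg}

The next lemma says that every twisted leaf looks like this example in a suitable direction. From now on $z=x+iy\in\C^r$ and $w=t+iv\in\C$.

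\begin{lem}\label{normal}
Let $\xi_0\in X$ be twisted. There are a ball $B\subset\C^{r+1}$ centered at $0$ and a smooth embedding $\Phi(\zeta,z,w)$ of a neighborhood of $\overline G\times\overline B$ into $\C^n$ with the following properties.
\begin{enumerate}
\item $\Phi$ has first component $\zeta$, it is holomorphic in $\zeta$, $\Phi(\zeta,0,0)=\Gamma(\zeta,\xi_0)$, and $\db\Phi$ is flat on $\{y=0,v=0\}$.
\item $\Phi^{-1}(\Omega)=\{v>\psi(\zeta,z,t)\}$, where $\psi$ is smooth,
$$\psi=Q_\zeta(y)+O\big((|z|+|t|)|y|^2\big),$$
and $Q_\zeta$ is a positive definite quadratic form depending smoothly on $\zeta$.
\item There is a nonconstant holomorphic function $\tau$ near $\overline G$, with $\im\tau>0$, such that
$$\min_{y_2,\dots,y_r}Q_\zeta(y)=y_1^2/\im\tau(\zeta).$$
\end{enumerate}
\end{lem}

\begin{proof}
Take Darboux coordinates $(x,\eta,t)$ on $X$, centered at $\xi_0$, in which the contact structure is the kernel of $dt-2\eta\cdot dx$. The image of $\{\eta=0\}$ under $\gamma(\zeta,\cdot)$ is totally real. Indeed, if $Y$ and $JY$ are tangent to it, then they lie in $HM_\zeta$, so they are tangent to the image of a Legendrian $\{\eta=0,\ t=\text{const}\}$. Thus $d\vartheta(Y,JY)=0$, and $Y=0$ by strong pseudoconvexity.

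Extend $\Gamma(\zeta,x,0,t)$ almost holomorphically from $(x,t)$ to $(z,w)$ by Borel's construction, with cutoffs independent of $\zeta$. For small $B$ the extension $\Phi$ is an embedding satisfying (1). The hypersurface $\Phi^{-1}(M)$ contains $\{y=0,v=0\}$. Along this set the vectors $\partial_{x_j}$ are complex tangential, so the vectors $\partial_{y_j}$ are tangential too. Hence the hypersurface is a graph $v=\psi$, with $\psi$ vanishing to second order on $y=0$. After replacing $(\eta,t)$ by $(-\eta,-t)$ if necessary, $\Omega$ corresponds to $v>\psi$. The Levi form of $M_\zeta$ at $\gamma(\zeta,\xi_0)$ is then a positive multiple of $Q_\zeta$. This proves (2).

The vectors $\partial_{x_l}\gamma$ form a complex basis of $HM_\zeta$ at $\gamma(\zeta,\xi_0)$. So at $\xi_0$ we have $\partial_{\eta_j}\gamma=\sum_l\mathcal T_{lj}(\zeta)\partial_{x_l}\gamma$, with a matrix $\mathcal T$ holomorphic in $\zeta$. The space $N_\zeta(\xi_0)$ is spanned by the vectors $\partial_{\eta_j}-\sum_l\mathcal T_{lj}\partial_{x_l}$, so $\mathcal T$ is not constant.

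In the coordinates $\Phi$, the map $\gamma(\zeta,\cdot)$ has the form $z=x+O(|\eta|)$, $w=t+O(|\eta|^2)$. At points with Darboux coordinates $(0,\eta,0)$ we have $z=\mathcal T\eta+O(|\eta|^2)$, and $HM_\zeta$ is annihilated by a form
$$dw-2(Q_\zeta y)\cdot dz+O(|\eta|^2),$$
namely $2i\partial(v-\psi)$ up to a flat error. Here $Q_\zeta$ is regarded as a symmetric matrix. Evaluating this form on the images of the contact vectors $\partial_{x_j}+2\eta_j\partial_t$ gives $\eta=Q_\zeta(\im\mathcal T)\eta+O(|\eta|^2)$. Thus $\im\mathcal T=Q_\zeta^{-1}$.

This symmetric matrix is not constant. After a simultaneous rotation of $x$ and $\eta$, the function $\tau=\mathcal T_{11}$ is therefore not constant. Finally, the minimum in (3) equals $y_1^2/(Q_\zeta^{-1})_{11}$ by the Cauchy-Schwarz inequality.
\end{proof}

\subsection{The twisted case}

Put $\Omega_G=\Omega\cap(G\times\C^{r+1})$ and write $\zeta=(\zeta_1,\zeta'')$. The following proposition is the main step. Its forms are only approximately closed, but the last conclusion leaves room for a correction.

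\begin{pro}\label{core}
Let $\xi_0$ be twisted and let $V$ be a neighborhood of $(0,\xi_0)$. After a translation and a unitary change of $\zeta$, there exist
\begin{itemize}
\item a disc $\Delta_1$ with $\overline{\Delta}_1\times\{0\}\subset G$,
\item a bounded open subset $D$ of $\Delta_1\times\{0\}\times\C^{r+1}$ contained in $\Omega\cap V$,
\item a smooth $(0,1)$-form $\beta$ on $\overline G$ vanishing near $\partial\Delta_1\times\{0\}$,
\end{itemize}
and a constant $C_1$, with the following property. For every $L>0$ there are $\epsilon>0$ and forms $F_m=g_m\beta$, $m\geq1$, with $g_m\in C^\infty(\overline G\times\C^{r+1})$, such that
\begin{enumerate}
\item $|F_m|\le C_1$ on $\Omega_G$;
\item $\db F_m$ and each of its derivatives tend to $0$ uniformly on $\Omega_G$;
\item for each $m$, no function $u$ on $D$ satisfies $|u|\le L$ and $|\db u-F_m|\le\epsilon$.
\end{enumerate}
In {\rm(3)} the form $F_m$ is pulled back to $D$.
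\end{pro}

\begin{proof}
\emph{Step 1. Choices.} Take $\Phi$ and $\tau$ from Lemma \ref{normal}. There are points arbitrarily close to $0$ where $d\tau\ne0$. Move one of them to the origin, rotate so that $\partial_{\zeta_1}\tau\neq0$ there, and identify the $\zeta_1$-axis with $\C$. We obtain concentric discs $\Delta\Subset\Delta_1$ such that $\overline{\Delta}_1\subset G$, $\tau$ is injective on $\overline{\Delta}_1$, and $\Phi(\overline{\Delta}_1\times\{0\})\subset V$.

Choose $\mu>0$ so that the horizontal line of height $1/(2\mu)$ meets the open set $\tau(\Delta)$. Choose a closed disc $K'\subset\tau(\Delta)$ strictly below this line, and a disc $\Delta_0\Subset\Delta$ with $\tau(\overline{\Delta}_0)$ strictly above it. Fix $\nu>1$ so close to $1$ that
$$\kappa_0:=\sup_{\Delta_0}\frac{\nu}{\im\tau}<2\mu<\kappa_1:=\min_{\alpha\in K'}\frac1{\nu\im\alpha},$$
and put $\kappa=\sup_\Delta\nu/\im\tau$. Take a smooth function $\chi\ge0$, $\chi\not\equiv0$, supported in $K'$, and set
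$$\beta=\chi(\tau)\,d\bar\tau .$$
This form is $\db$-closed and vanishes near $\partial\Delta_1\times\{0\}$. Its pull-back to $\Delta$ is $b\,d\bar\zeta_1$, where $b$ is supported in $K=\Delta\cap\tau^{-1}(K')$ and $\int_\Delta b\,\tau'dA=\int\chi\,dA>0$. The set $\Delta\setminus K$ is connected. So Lemma \ref{model} applies to these data.

Shrink $B$ so that $\Phi(\Delta_1\times B)\subset V$ and
\begin{equation}\label{pinch}
\nu^{-1}Q_\zeta(y)\le\psi\le\nu Q_\zeta(y)\quad\text{on }\overline G\times B,
\end{equation}
and put $D=\Omega\cap\Phi(\Delta_1\times B)$. Take $\varphi\in C_c^\infty(B)$, equal to $1$ near $0$, with $\db\varphi$ flat on $\R^{r+1}$. Write real points as $(x_1,s)$, where $s=(x',t)$ and $x'=(x_2,\dots,x_r)$. Choose an open interval $I\ni0$ and an open cube $S\subset\R^r$ such that $\varphi=1$ near $\overline I\times\overline S$. Fix $\theta\in C_c^\infty(S)$ with $\theta\ge0$ and $\int\theta\,ds=1$. Put
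$$C_0=\sup|\varphi|\,\sup|\beta|,\qquad C_1=C_0+1,\qquad C_2=\sup_{G\times B}|\partial_{\zeta_1}\Phi| .$$
None of these choices involves $L$. Given $L$, take $\epsilon_0$ and $E_0$ from Lemma \ref{model}, and put $\epsilon=\min(1,\epsilon_0/C_2)$.

\medskip

\emph{Step 2. The building blocks.} For a nonempty finite set $A\subset I$ and large $\lambda$, define in the coordinates $\Phi$
$$f_\lambda=\varphi(z,w)\,e^{i\lambda w}\sum_{a\in A}h\big(\sqrt\lambda\,(z_1-a)\big)\,\beta ,$$
and extend by zero to $\overline G\times\C^{r+1}$. Put
$$A_\lambda=A+\lambda^{-1/2}E_0,\qquad\Lambda_A=\{\Phi(\zeta,x,t):\zeta\in\overline G,\ (x,t)\in\R^{r+1}\cap\supp\varphi,\ x_1\in A\}.$$
Then $A_\lambda\subset I$ for large $\lambda$, and $\Lambda_A$ is a compact subset of $\partial\Omega$. As $\lambda\to\infty$:
\begin{itemize}
\item[(i)] $\sup_{\Omega_G}|f_\lambda|\le C_0+o(1)$, and $f_\lambda\to0$ uniformly on the part of $\Omega_G$ outside any neighborhood of $\Lambda_A$;
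\item[(ii)] $\db f_\lambda$ and each of its derivatives tend to $0$ uniformly on $\Omega_G$;
\item[(iii)] $\sup_{\Lambda_{A_\lambda}}|f_\lambda|\to0$.
\end{itemize}
Indeed, where $v>\psi$ and $\tau(\zeta)\in K'$, we have $v\ge\kappa_1y_1^2$ and $v\ge c|y|^2$ by \eqref{pinch}. Since $\kappa_1>2\mu$, \eqref{hbound} gives there
$$\big|e^{i\lambda w}h(\sqrt\lambda(z_1-a))\big|\le\exp\big(-c'\lambda(v+|y|^2+(x_1-a)^2)\big)$$
with $c'>0$. This proves (i). Derivatives cost only powers of $\lambda$. Moreover, every term of $\db f_\lambda$ contains a factor coming from $\db\varphi$ or $\db\Phi^{-1}$, which is flat on $\{y=0,v=0\}$. This proves (ii). At a real point with $x_1=a+\lambda^{-1/2}\sigma$, $\sigma\in E_0$, the term indexed by $a$ is zero and the other terms are exponentially small. This proves (iii).

Let $f$ be a smooth multiple of $\beta$ on $\overline G\times\C^{r+1}$. Call the pair $(f,A)$ \emph{admissible} if $\sup_{\Omega_G}|f|<C_1$ and $|f|<1$ on $\Lambda_A$. In that case $\sup|f|<1$ on some neighborhood of $\Lambda_A$, and this neighborhood contains $\Lambda_{A_\lambda}$ for large $\lambda$. By (i) and (iii), the pair $(f+f_\lambda,A_\lambda)$ is then admissible for all large $\lambda$.

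\medskip

\emph{Step 3. Boundary values.} In Steps 3--5, $\zeta$ lies in $\Delta_1$. Consider functions $u$ on $D$ with $|u|\le L$ and $|\db u|\le C_1+1$. For $a\in I$ and small $v>0$ put
$$u_{a,v}(\zeta,s)=u\big(\Phi(\zeta,a,x',t+iv)\big),\qquad(\zeta,s)\in\Delta\times S.$$
These points are at distance comparable to $v$ from $\partial D$. Let $\tilde u$ be given by Lemma \ref{reg}(3). At these points $u-\tilde u=O(v)$. Also $\partial_{\bar w}(\tilde u\circ\Phi)=O(1)$, because $d\tilde u=O(1/v)$ and $\partial_{\bar w}\Phi=O(v)$. Apply $\partial_v=i\partial_t-2i\partial_{\bar w}$ to $e^{-i\lambda w}\,\tilde u\circ\Phi$ and integrate by parts in $t$. For $\phi\in C_c^\infty(S)$, $0<v'<v$ and $0\le\lambda\le1/v$, this gives
\begin{equation}\label{trace}
\Big|\int_Su_{a,v}\,e^{-i\lambda(t+iv)}\phi\,ds-\int_Su_{a,v'}\,e^{-i\lambda(t+iv')}\phi\,ds\Big|\le C_\phi\,v ,
\end{equation}
with $C_\phi$ independent of $u,a,\zeta,\lambda$.

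Taking $\lambda=0$, we see that $u_{a,v}$ has a weak-$*$ limit $u_{a,0}\in L^\infty(\Delta\times S)$ as $v\to0$. Then \eqref{trace} also holds with $v'=0$, for almost every $\zeta$. By the uniformity of \eqref{trace}, if $u^j\to u$ locally uniformly within this class of functions and $a_j\to a\in I$, then
\begin{equation}\label{weak}
u^j_{a_j,0}\to u_{a,0}\quad\text{weak-}* .
\end{equation}

Put $\|g\|^2=\int_\Delta\int_S|g|^2\theta\,ds\,dA$. For an admissible pair define
$$\mathcal E(f,A)=\inf\Big\{\max_{a\in A}\|u_{a,0}\|^2:\ |u|\le L,\ |\db u-f|\le\epsilon\text{ on }D\Big\},$$
where $\inf\emptyset=\infty$. If this number is finite, it is at most $L^2\operatorname{area}(\Delta)$. We claim that
\begin{equation}\label{gain}
\liminf_{\lambda\to\infty}\mathcal E(f+f_\lambda,A_\lambda)\ge\mathcal E(f,A)+\epsilon_0 .
\end{equation}

The claim implies the proposition. Start from the pair $(0,\{0\})$ and apply Step 2 successively $N$ times, where $N\epsilon_0/2>L^2\operatorname{area}(\Delta)$. Each time, take $\lambda$ so large that the new pair is admissible, $\mathcal E$ increases by at least $\epsilon_0/2$ or is infinite, and the derivatives of $\db f_\lambda$ of orders $0,\dots,m$ are at most $1/(mN)$ on $\Omega_G$. The final form $F_m$ has $\mathcal E=\infty$, which is (3). Properties (1) and (2) hold by construction.

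\medskip

\emph{Step 4. Rescaling.} To prove \eqref{gain}, we may assume that its left side is finite. Take a sequence $\lambda\to\infty$ and competitors $u^\lambda$ for $\mathcal E(f+f_\lambda,A_\lambda)$ whose values tend to the lower limit. After passing to a subsequence, $u^\lambda\to u$ locally uniformly on $D$. By (i), $u$ is a competitor for $\mathcal E(f,A)$. Fix $a\in A$ with $\|u_{a,0}\|^2\ge\mathcal E(f,A)$.

On compact subsets of
$$\mathcal R=\{(\zeta,z,\omega)\in\Delta_1\times\C^r\times\C:\ \im\omega>\nu Q_\zeta(y)\}$$
and for large $\lambda$, define
\begin{align*}
\Phi_{s,\lambda}(\zeta,z,\omega)&=\Phi\big(\zeta,(a,x')+\lambda^{-1/2}z,\ t+\lambda^{-1}\omega\big),\\
W_\lambda&=\int_S(u^\lambda\circ\Phi_{s,\lambda})\,e^{-i\lambda t-i\omega}\,\theta(s)\,ds .
\end{align*}
The following estimates are uniform in $s\in S$ and on compact subsets of $\mathcal R$.

By \eqref{pinch}, $\Phi_{s,\lambda}$ takes values in $D$, at distance comparable to $1/\lambda$ from $\partial D$. Let $P_{s,\lambda}$ be obtained from $\Phi_{s,\lambda}$ by replacing $\Phi(\zeta,\cdot)$ with its Taylor polynomial of degree two at the real point $(a,s)$. By Lemma \ref{normal}(1), $P_{s,\lambda}$ is holomorphic in $(\zeta,z,\omega)$. We have $P_{s,\lambda}-\Phi_{s,\lambda}=O(\lambda^{-3/2})$, so Lemma \ref{reg}(3) gives
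$$u^\lambda\circ P_{s,\lambda}-u^\lambda\circ\Phi_{s,\lambda}=O(\lambda^{-1/2}).$$
Thus $W_\lambda=W'_\lambda+o(1)$, where $W_\lambda'$ is defined with $P_{s,\lambda}$ in place of $\Phi_{s,\lambda}$.

We compute $\db W'_\lambda$ by Lemma \ref{reg}(2). The derivatives of $P_{s,\lambda}$ in $z$ and $\omega$ tend to $0$, and its derivative in $\zeta$ has length at most $C_2+o(1)$. The forms $P_{s,\lambda}^*f$ converge uniformly to a form that is smooth in $s$, so their contribution is $o(1)$ by the Riemann-Lebesgue lemma. The coefficients of $f_\lambda$ have gradient $O(\lambda)$ in the region considered, so
$$P_{s,\lambda}^*f_\lambda=e^{i\lambda t+i\omega}h(z_1)b(\zeta)\,d\bar\zeta+o(1).$$
By Lemma \ref{reg}(1), a subsequence of $W_\lambda$ therefore converges locally uniformly on $\mathcal R$. The limit $W$ is holomorphic in $(z,\omega)$ and satisfies
\begin{equation}\label{limit}
|W|\le Le^{\im\omega},\qquad|\partial_{\bar\zeta}W-b(\zeta)h(z_1)|\le C_2\epsilon\,e^{\im\omega}\le\epsilon_0e^{\im\omega}.
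\end{equation}

A real translation of $(z_2,\dots,z_r,\omega)$ in $W_\lambda$ amounts to a translation of $\theta$ by $O(\lambda^{-1/2})$. So $W$ is invariant under such translations. It is holomorphic in these variables, and the fibers of $\mathcal R$ over $(\zeta,z_1)$ are convex and nonempty. Hence $W=W(\zeta,z_1)$ is a function on $\Delta_1\times\C$.

By Lemma \ref{normal}(3), the infimum of $\im\omega$ on a fiber is $\nu y_1^2/\im\tau(\zeta)$. Thus \eqref{limit} shows that $W$ satisfies the hypotheses of Lemma \ref{model}. We obtain $\sigma\in E_0$ with
$$\int_\Delta|W(\zeta,\sigma)|^2dA\ge\epsilon_0 .$$

\medskip

\emph{Step 5. Orthogonality.} Put $a_\lambda=a+\lambda^{-1/2}\sigma\in A_\lambda$, $g_\lambda=u^\lambda_{a_\lambda,0}$ and $g=u_{a,0}$. By \eqref{weak},
$$\|g_\lambda\|^2=\|g\|^2+\|g_\lambda-g\|^2+o(1).$$
Apply \eqref{trace} with $v=1/\lambda$, $v'=0$ and $\phi=\theta$, and apply the Riemann-Lebesgue lemma to $g$. In $L^2(\Delta)$ we get
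$$\int_S(g_\lambda-g)e^{-i\lambda t}\theta\,ds=W_\lambda\big(\zeta,(\sigma,0,\dots,0),i\big)+o(1)=W(\zeta,\sigma)+o(1).$$
By the Cauchy-Schwarz inequality, $\liminf\|g_\lambda-g\|^2\ge\epsilon_0$. Hence $\liminf\|g_\lambda\|^2\ge\mathcal E(f,A)+\epsilon_0$, which proves \eqref{gain}.
\end{proof}

\subsection{The product case}

The following result is essentially due to Sergeev-Henkin \cite{SH}. We include a short proof for merely bounded data.

\begin{pro}\label{product}
A product $\Pi=D_1\times\dots\times D_N$ of smoothly bounded strongly convex domains has uniform estimates in degree $1$.
\end{pro}

\begin{proof}
Assume $0\in\Pi$. By dilation, mollification and weak-$*$ compactness, it suffices to treat $f=\db U$ with $U\in C^\infty(\overline\Pi)$. Let $\mathcal C_j$ be the Cauchy-Leray integral in the $j$-th factor. For $l\ge0$, let $B_{j,l}U$ be $U-\mathcal C_jU$ with the $j$-th variable multiplied by $1-2^{-l}$. Put $B_{j,-1}=0$ and $T_{j,l}=B_{j,l}-B_{j,l-1}$. These operators preserve $C^\infty(\overline\Pi)$ and commute for different $j$. By (C),
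$$\|T_{j,l}U\|_\infty\le C(1+l)\|U\|_\infty,\qquad\|T_{j,l}U\|_\infty\le C2^{-l/2}\|\db U\|_\infty .$$
The function $u=U-\mathcal C_1\cdots\mathcal C_NU$ solves $\db u=f$, and pointwise in $\Pi$
$$u=\sum_{\emptyset\ne J\subset\{1,\dots,N\}}(-1)^{|J|-1}\sum_{(l_j)_{j\in J}}\Big(\prod_{j\in J}T_{j,l_j}\Big)U .$$
In each term, let the operator with the largest index $l$ act first. Use the second estimate for it and the first estimate for the others. The term is then at most $C(1+l)^{N-1}2^{-l/2}\|f\|_\infty$. There are $O((1+l)^{N-1})$ terms with largest index $l$, so $\|u\|_\infty\le C\|f\|_\infty$.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(1)$ in Theorem \ref{local}]
Extend the CR diffeomorphism from $\mathbb B^k\times X$ into $\partial\Omega$ to a local diffeomorphism $\Psi$ of $\C^n$, with $\db\Psi$ flat on $\mathbb B^k\times X$. If $r\ge1$, it takes the pseudoconvex side to $\Omega$, since it preserves the Levi form. After a local biholomorphism of $\C^{r+1}$, the side of $X$ corresponding to $\Omega$ is strongly convex; this can also be arranged when $r=0$.

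We may assume that $U$ is a small ball about $p$. Choose a product $\Pi$ of a small ball and a small smoothly bounded strongly convex domain, such that $\Psi(\Pi)\subset\Omega$ is relatively compact in $U$ and agrees with $\Omega$ near $p$.

Solve $\db u_0=f$ in $L^2(\Omega\cap U)$, and take $\tilde u_0$ from Lemma \ref{reg}(3). Then $u_0-\tilde u_0$ and $\db\tilde u_0$ are bounded, and $|d\tilde u_0|\le C\delta^{-n-1}$. By flatness, $\db(\tilde u_0\circ\Psi)$ is bounded on $\Pi$. Proposition \ref{product} gives a bounded function $u_1$ such that $g=\tilde u_0\circ\Psi-u_1$ is holomorphic on $\Pi$.

Since $g\in L^2(\Pi)$, each derivative of $g$ grows at most polynomially at the boundary. By flatness again, $\db(g\circ\Psi^{-1})$ is smooth up to $\partial\Omega$ near $p$. By (A) and (B), it equals $\db u_2$ on $\Omega$ near $p$, with $u_2$ bounded. Then
$$u=u_0-g\circ\Psi^{-1}+u_2=(u_0-\tilde u_0)+u_1\circ\Psi^{-1}+u_2$$
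is a bounded solution near $p$.
\end{proof}

\subsection{Failure of local and global estimates}

For a bounded domain $\Omega'$, let $Z(\Omega')$ be the Banach space of $\db$-closed $(0,1)$-forms that are continuous on $\overline{\Omega'}$. For an open set $V$ and an integer $j$, let $Z_{V,j}\subset Z(\Omega')$ consist of the forms having a solution bounded by $j$ on $\Omega'\cap V$. This set is convex and symmetric, and it is closed by weak-$*$ compactness. We keep the notation of \S\ref{foliation}.

\begin{lem}\label{baire}
Suppose that every neighborhood of $0$ in $X$ contains a twisted point. Let $\Omega'\subset\Omega$ be a domain as in {\rm(A)} which agrees with $\Omega$ near $p$. Assume that $\Omega'\subset\Omega_G$ or that $k=1$. Then some $f\in Z(\Omega')$ has no bounded solution on $\Omega'\cap V$ for any neighborhood $V$ of $p$.
\end{lem}

\begin{proof}
Otherwise, by Baire's theorem, $Z_{V,j}$ has an interior point for some $j$ and some small ball $V$ about $p$. Then there is $C$ such that every $f\in Z(\Omega')$ has a solution on $\Omega\cap V$ bounded by $C\|f\|_\infty$.

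Apply Proposition \ref{core} with this $V$ and with $L=C(C_1+1)$. If $k=1$, redefine $F_m$ to be zero for $\zeta\notin\Delta_1$. In both cases $F_m$ is smooth on $\overline{\Omega'}$, and $\db F_m\to0$ in $C^\infty(\overline{\Omega'})$. By (A) there are smooth forms $R_m\to0$ with $\db R_m=\db F_m$. For large $m$, the form $F_m-R_m\in Z(\Omega')$ has a solution $u$ on $\Omega\cap V$ with $|u|\le L$, and $|\db u-F_m|\le\epsilon$. By Lemma \ref{reg}(2), the restriction of $u$ to $D$ contradicts Proposition \ref{core}(3).
\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem \ref{local}]
Apply Lemma \ref{baire} with $\Omega'$ from (B). It shows that (1) excludes twisted points near $0$, and then $p$ is a product point.
\end{proof}

The two implications also show that $p$ is a product point \emph{if and only if} some neighborhood of $0$ in $X$ contains no twisted point.

\begin{proof}[Proof of Theorem \ref{global}]
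Part (2) is Lemma \ref{baire} with $\Omega'=\Omega$.

For (1), suppose that uniform estimates hold in degrees $1,\dots,k+1$. Take $\Delta_1,D,\beta,C_1$ from Proposition \ref{core} with $V=\C^n$. We extend the forms $F_m$ away from $\{\zeta''=0\}$ by the Koszul complex, as in \cite{Ho}.

Let $e_2,\dots,e_k$ be symbols which anticommute with one another and with $1$-forms. Let $\iota$ be the antiderivation with $\iota e_j=\zeta_j$ which annihilates ordinary forms, and put $\nabla=\db-\iota$. A $(0,q)$-form times $j$ symbols is given degree $q-j$. Then $\nabla^2=0$, and $\nabla$ raises the degree by one.

If $H$ is bounded on $\Omega$, has degree $d\in\{1,2\}$, and satisfies $\nabla H=0$, then
\begin{equation}\label{koszul}
H=\nabla u\quad\text{for some $u$ of degree $d-1$ with }\|u\|_\infty\le C\|H\|_\infty .
\end{equation}
Indeed, the part of $H$ with the largest number $j\le k-1$ of symbols is $\db$-closed, and its form degree is $j+d\le k+1$. Write it as $\db u_j$ with a uniform bound. Then $H-\nabla u_j$ is bounded and $\nabla$-closed, and its terms have fewer symbols. So \eqref{koszul} follows by induction.

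Take $\chi_0\in C_c^\infty(\C)$ equal to $1$ near $0$. Choose its support so small that $\overline{\Delta}_1\times(\supp\chi_0)^{k-1}\subset G$ and $\beta=0$ near $\partial\Delta_1\times(\supp\chi_0)^{k-1}$. The element
$$\Xi=\prod_{j=2}^k\Big(\chi_0(\zeta_j)+e_j\wedge\frac{\db\chi_0(\zeta_j)}{\zeta_j}\Big)$$
is smooth, has degree $0$, and satisfies $\nabla\Xi=0$. Given $L$, take $\epsilon$ and $F_m$ from Proposition \ref{core}. Put $H_m=\Xi\wedge F_m$ for $\zeta_1\in\Delta_1$, and extend by zero. Then $H_m$ is smooth on $\Omega$, it is bounded independently of $L$ and $m$, and $\nabla H_m\to0$ uniformly.

By \eqref{koszul} there are $R_m$ with $\nabla R_m=\nabla H_m$ and $\|R_m\|_\infty\to0$. A second application gives $H_m-R_m=\nabla u$, with $\|u\|_\infty\le C'$ for large $m$. The constant $C'$ does not depend on $L$, so we may take $L=C'$. Let $u_0$ and $H_{m,0}$ be the parts of $u$ and $H_m$ without symbols. Then
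$$|\db u_0-H_{m,0}|\le\|R_m\|_\infty+C''|\zeta''| ,$$
and $H_{m,0}=F_m$ on $D$. For large $m$, Lemma \ref{reg}(2) shows that $u_0|_D$ contradicts Proposition \ref{core}(3).
\end{proof}

\subsection{Bounded symmetric domains}

\begin{proof}[Proof of Theorem \ref{sym}]
Products of balls are covered by Proposition \ref{product}. Any other bounded symmetric domain has an irreducible factor of rank at least two. Uniform estimates pass from a product to a factor, by pulling back the datum and restricting the solution. So it remains to prove the last assertion.

Let $\mathcal L$ be the Lie ball in $\C^3$. It is convex, and it is linearly equivalent to the ball of symmetric $2\times2$ matrices in the operator norm. The Cayley transform $Z\mapsto(Z-iI)(Z+iI)^{-1}$ maps the domain of Example \ref{siegel} onto this matrix ball. It is biholomorphic near the boundary point $(\zeta,z,w)=(i\frac{1+t}{1-t},0,0)$, where $0\le t<1$, and sends it to $\operatorname{diag}(t,-1)$. Every boundary point of $\mathcal L$ with singular values $1$ and $t$ is equivalent to this one under a linear automorphism. All these points are therefore regular of nullity one and are not product points. So Theorem \ref{global}(2) applies to each of them.

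Now let $\Omega$ be irreducible of rank $\ell\ge2$. We use standard facts from \cite{Lo}. The domain $\Omega$ is the unit ball of a simple positive Hermitian Jordan triple. Each $p\in\partial\Omega$ has the form $\sum t_jc_j$, where $c_1,\dots,c_\ell$ are orthogonal primitive tripotents and $1=t_1\ge t_2\ge\dots\ge t_\ell\ge0$. Points with $t_2<1$ are dense in $\partial\Omega$. Fix such a point $p$.

The Peirce $2$-space of $c_1+c_2$ is simple, of rank two and of tube type. Its unit ball is therefore a Lie ball in some $\C^N$ with $N\ge3$, and we may take $c_1,c_2=\frac12(1,\pm i,0,\dots,0)$. The Peirce projection onto this space is contractive and annihilates $c_3,\dots,c_\ell$. The coordinate projection $\C^N\to\C^3$ is contractive too, because it is the average of the identity and a real orthogonal map. Their composition is a linear map $\pi:\Omega\to\mathcal L$.

The norm of an orthogonal sum is the larger of the two norms. Hence
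$$P(Z)=Z+\sum_{j\ge3}t_jc_j$$
maps $\mathcal L$ into $\Omega$. It satisfies $\pi\circ P=\mathrm{id}$ and $P(c_1+t_2c_2)=p$. Let $f\in Z(\mathcal L)$ have no bounded solution near $c_1+t_2c_2$. Then $\pi^*f\in Z(\Omega)$ has no bounded solution $u$ near $p$, since $u\circ P$ would be one for $f$.

Consequently, for every ball $V$ meeting $\partial\Omega$, the union $\bigcup_jZ_{V,j}$ is a proper linear subspace of $Z(\Omega)$. So each closed set $Z_{V,j}$ is nowhere dense. Let $V$ run through those of these balls which have rational center and radius. Baire's theorem gives a form in $Z(\Omega)$ outside all the sets $Z_{V,j}$, and this form has the required property.
\end{proof}

\begin{rem}
The product condition at regular points is not sufficient for global estimates, because there can be other obstructions where the Levi rank jumps. In the examples of \cite{B, Du}, every regular point is a product point. For general domains with $k\ge2$, we have not determined whether the failure in Theorem \ref{global}(1) must already occur in degree $1$.
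\end{rem}

\end{document}
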